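\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbr}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\title{Bubbles in high dimensional Gaussian waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many closed components does the zero set of a Gaussian field have per
unit volume, when the dimension $d$ is large? This number is the
Nazarov--Sodin constant, and the known upper and lower bounds for it are an
exponential apart. We find its asymptotics for the three classical ensembles.
For the monochromatic wave it is $\exp\{-(e/2)^{d+o(d)}\}$, and the exponent
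is, up to a factor $e^{O(\log^2d)}$, the reciprocal of Pleijel's constant.
The reason is a large deviation one: no way of closing up a component is much
cheaper than pushing the field down on a round sphere. For Kostlan polynomials
and for band-limited fields the logarithm of the constant is asymptotic to
$-\frac14d^2\log3$ and to $-\frac14d^2\log d$, respectively.
\end{abstract}

\noindent\emph{AMS classification:} Primary 60G15, 60F10; secondary 60G60, 35J05.

\noindent\emph{Keywords:} Gaussian field, nodal domain, Nazarov--Sodin
constant, large deviations, high dimension.

\section{Introduction}

Let $X=(X(x),\,x\in\bbr^d)$ be a smooth centered stationary Gaussian field
with covariance function $R(x)=Ee^{i\xi\cdot x}$, where $\xi$ is a rotation
invariant random vector. Write $\mathcal N(T)$ for the number of connected
components of $\{X=0\}$ contained in the ball $B_T=B(0,T)$. For the fields
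considered below, Nazarov and Sodin \cite{NS16} proved that
\begin{equation}\label{e:nu}
\nu_d=\lim_{T\to\infty}\frac{E\mathcal N(T)}{\vol(B_T)}
\end{equation}
exists and is positive. How large is it? Three choices of $\xi$ have received
most of the attention; see \cite{NS16,SW} for background.
\begin{itemize}
\item The \emph{Bargmann--Fock field}: $\xi$ is standard normal. Here $\nu_d$
governs the number of components of a real hypersurface defined by a Kostlan
polynomial of high degree.
\item The \emph{band-limited fields}: $\xi$ is uniform on
$\{a\le|\xi|\le1\}$, for a fixed $0\le a<1$. These are the local limits of
random sums of Laplace eigenfunctions.
\item The \emph{monochromatic wave}: $\xi$ is uniform on the unit sphere. A
random spherical harmonic of degree $n\to\infty$ on $S^d$ has about
$\nu_d\vol(S^d)n^d$ nodal components.
\end{itemize}

No formula for $\nu_d$ is known when $d\ge2$, and its order of magnitude for
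large $d$ has been an open question. By counting critical points, Gayet and
Welschinger \cite{GW16a,GW17} obtained upper bounds of the form $e^{-cd^2}$.
Their lower bounds \cite{GW14,GW16b} are at least doubly exponentially small.
For the monochromatic wave, lower bounds come from the radial barrier of
\cite{NS09}; see \cite{IR} for the plane and \cite{dCI} for higher
dimensions. As far as we know, it has not been decided for any of the three
ensembles whether $\log(1/\nu_d)$ grows polynomially or exponentially.

In this paper we decide this, and identify the rates. Let $\omega_d$ be the
volume of the unit ball, let $j$ be the first positive zero of the Bessel
function $J_{d/2-1}$, and let
\[
\gamma_d=\frac{(2\pi)^d}{\omega_d^2\,j^d}
\]
be the constant in Pleijel's bound on the number of nodal domains
\cite{Pl,BM}. Our main result, Theorem \ref{t:main}, says that for the
monochromatic wave
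\begin{equation}\label{e:main}
\frac{e^{-C\log^2d}}{\gamma_d}\ \le\ \log\frac1{\nu_d}\ \le\
\frac{d^4}{\gamma_d}\,.
\end{equation}
Since $\gamma_d=(2/e)^{d+o(d)}$, the constant is doubly exponentially small.
For the other ensembles it is much larger. Theorem \ref{t:other} gives
$\log\nu_d\sim-\frac14d^2\log3$ for the Bargmann--Fock field and
$\log\nu_d\sim-\frac14d^2\log d$ for the band-limited fields.

The approach to \eqref{e:main} comes from Adler and Samorodnitsky \cite{AS}.
They measure the cost of a hole in a high excursion set by the least squared
norm of an element of the reproducing kernel Hilbert space that creates the
hole. By duality, this cost is controlled by the energies of measures carried
by the sets where the field is constrained. For a hole bounded by a sphere of
radius $\rho$ they show that the relevant energy is $D(\rho)$, that of the
uniform measure on the sphere \cite[Theorem 4.1]{AS}. For the monochromatic
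wave $D(\rho)=R(\rho)^2$, and at the first radii where $R$ is negative this
is $\gamma_d$ up to a power of $d$.

Our level is zero, so the large parameter has to be the dimension. Moreover,
a nodal domain may have any shape and size, and the fluctuations of the field
may help to close it up. The main work is to show that none of this lowers
the cost much. That gives the first inequality in \eqref{e:main}. The second
inequality is a quantitative version of the known barrier argument.

In Section \ref{s:ld} we call a point exceptional if the field does not look
like a typical high dimensional saddle there, and use an energy estimate to
bound the probability of having many such points. Section \ref{s:geom} is
deterministic. It shows that every bounded nodal domain forces a large volume
of exceptional points. The two are combined in Section \ref{s:mono}, and the
other ensembles are treated in Section \ref{s:other}.

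Throughout, $d$ is sufficiently large and $c,C$ are positive constants that
do not depend on $d$. We write $|\cdot|$ for the Euclidean norm of a vector,
matrix or tensor, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1$ for the
sum of the singular values. A nodal domain of $g$ is a component of
$\{g\ne0\}$. For all our fields, zero is almost surely a regular value
\cite[Chapter 6]{AW}. Standard Gaussian inequalities are used as they appear
in \cite{Le,Ve}. We also use the classical estimates \cite[\S10.21]{DLMF}
\begin{equation}\label{e:bessel}
j=\frac d2+\frac{|a_1|}{2^{1/3}}\Bigl(\frac d2\Bigr)^{1/3}+O(1),
\qquad cd^{-2/3}\le-J_{d/2-1}'(j)\le Cd^{-2/3},
\end{equation}
where $a_1=-2.338\ldots$ is the first zero of the Airy function.

\section{A large deviations bound}\label{s:ld}

Until Section \ref{s:other}, $X$ is the monochromatic wave. By a \emph{wave}
we mean a real solution of $\Delta g+g=0$ on $\bbr^d$. Waves are real
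analytic, and $X$ is almost surely a wave. Let $\sigma$ be the uniform
probability measure on $S^{d-1}$. The reproducing kernel Hilbert space $\cH$
of $X$ consists of the real functions
\[
h(x)=\int e^{ix\cdot\xi}\phi(\xi)\,\sigma(d\xi),\qquad
\|h\|_\cH=\|\phi\|_{L^2(\sigma)}<\infty .
\]
Put $V_d=(2\pi)^d/\omega_d$. The following estimate is of Agmon--H\"ormander
type \cite{AH}; what matters here is its dependence on $d$.

\begin{lemma}\label{l:energy}
For every $S>0$ and $h\in\cH$,
\[
\int_{B_S}h(x)^2\,dx\le\frac{SV_d}{d}\,\|h\|_\cH^2 .
\]
\end{lemma}

\begin{proof}
By the Schur test, with $e$ any unit vector,
\begin{align*}
\int_{\bbr^d}h^2e^{-|x|^2/2S^2}dx
&=(2\pi S^2)^{d/2}\iint e^{-S^2|\xi-\eta|^2/2}\phi(\xi)\overline{\phi(\eta)}
\,\sigma(d\xi)\sigma(d\eta)\\
&\le(2\pi S^2)^{d/2}\,\|h\|_\cH^2\int e^{-S^2|\xi-e|^2/2}\sigma(d\xi).
\end{align*}
In terms of $r=|\xi-e|$, the area element of $S^{d-1}$ is
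$(d-1)\omega_{d-1}r^{d-2}(1-r^2/4)^{(d-3)/2}dr$. This is at most the radial
volume element of $\bbr^{d-1}$. Hence the last integral is at most
$(2\pi/S^2)^{(d-1)/2}/(d\omega_d)$. The Gaussian weight is at least
$e^{-1/2}$ on $B_S$, and $e^{1/2}<\sqrt{2\pi}$.
\end{proof}

\begin{remark}\rm
In dual form, the lemma says that a signed measure $\psi(x)dx$ on $B_S$ has
energy $\iint R(x-y)\psi(x)\psi(y)\,dx\,dy\le d^{-1}SV_d\int\psi^2$. So
Lebesgue measure can serve as a test measure in dual problems like those of
\cite{AS}: requiring $h\ge1$ on one subset of $B_S$ and $h\le-1$ on another
costs at least $d/(SV_d)$ times their total volume, whatever their shapes.
\end{remark}

For a wave $g$ let
\[
M_g(x)=\nabla^2g(x)+\frac{g(x)}d\,I,\qquad
Q_g(x)=\Bigl(\sum_{n\ge0}2^{-n}|\nabla^ng(x)|^2\Bigr)^{1/2}\in[0,\infty].
\]
Thus $M_g$ is the traceless part of the Hessian. It equals the Hessian on
$\{g=0\}$, and $|M_g|\le2Q_g$. The \emph{exceptional set} $\cE(g)$ consists of
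the points at which at least one of the inequalities
\begin{equation}\label{e:typ}
Q_g\le d,\qquad |M_g|\ge\tfrac12,\qquad \|M_g\|\le\tfrac12d^{-1/4}
\end{equation}
fails.

\begin{theorem}\label{t:ld}
Let $S=5d^5$. For every $u>0$,
\[
P\bigl(\vol(\cE(X)\cap B_S)>1+SV_d\,u^2\bigr)\le e^{-u^2/2}.
\]
\end{theorem}

\begin{proof}
Define $\cE'(g)$ like $\cE(g)$, but with the stronger requirements
\[
Q_g\le d/2,\qquad |M_g|\ge\tfrac34,\qquad \|M_g\|\le\tfrac14d^{-1/4}.
\]
We first check that
\begin{equation}\label{e:rare}
P(0\in\cE'(X))\le e^{-cd^{3/2}}.
\end{equation}
Since $|\xi|=1$, we have $E|\nabla^nX(0)|^2=1$ for all $n$. So $Q_X(0)$ is the
norm of a Gaussian vector in a Hilbert space with $EQ_X(0)^2=2$, and
$P(Q_X(0)>d/2)\le e^{-cd^2}$. For a traceless symmetric matrix $B$,
\[
\Var\langle B,M_X(0)\rangle=E(\xi^TB\xi)^2=\frac{2|B|^2}{d(d+2)} .
\]
Therefore $|M_X(0)|^2$ is a multiple of a chi-square variable with
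$(d-1)(d+2)/2$ degrees of freedom, and has mean $1-1/d$. This gives
$P(|M_X(0)|<3/4)\le e^{-cd^2}$. Finally, for a unit vector $e$ the variance of
$e^TM_X(0)e$ is at most $2/d^2$. Using a $1/4$-net of the sphere,
\[
P\bigl(\|M_X(0)\|>\tfrac14d^{-1/4}\bigr)\le2\cdot9^de^{-d^{3/2}/256}.
\]
This proves \eqref{e:rare}.

Let $\mathcal T$ be the set of waves $f$ with $\vol(\cE'(f)\cap B_S)\le1$.
Since $\vol(B_S)\le e^{Cd\log d}$, stationarity, \eqref{e:rare} and Markov's
inequality give $P(X\in\mathcal T)\ge1/2$. By the Gaussian isoperimetric
inequality, outside an event of probability at most $e^{-u^2/2}$ we can write
\[
X=f+h,\qquad f\in\mathcal T,\quad\|h\|_\cH\le u .
\]
By the triangle inequality,
\[
\cE(f+h)\subset\cE'(f)\cup\{Q_h>\tfrac18d^{-1/4}\}.
\]
For each $n$, the squared $\cH$-norms of the entries of $\nabla^nh$ add up to
$\|h\|_\cH^2$. Lemma \ref{l:energy} then gives
$\int_{B_S}Q_h^2\le2SV_du^2/d$, and so
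\[
\vol\bigl(\{Q_h>\tfrac18d^{-1/4}\}\cap B_S\bigr)\le128\,d^{-1/2}SV_du^2
\le SV_du^2 .\qedhere
\]
\end{proof}

\section{Bounded nodal domains}\label{s:geom}

By the Faber--Krahn inequality, a bounded nodal domain of a wave has volume at
least $\omega_dj^d$. We now show that the exceptional set must be almost as
large, and that this can be seen within a ball of polynomial radius. Set
\[
v=\tfrac12\omega_dj^d=\frac{V_d}{2\gamma_d}\,.
\]
Comparing a ball with its inscribed cube gives $v\ge c(\sqrt d/2)^d$.

\begin{theorem}\label{t:geom}
Let $g$ be a wave having zero as a regular value, and let $\Omega$ be a
bounded nodal domain of $g$. There is a set $A\subset\Omega$ with
$\vol(A)\ge v$ such that
\[
\vol\bigl(\cE(g)\cap B(x,5d^5)\bigr)\ge v\,e^{-C\log^2d}
\quad\text{for all }x\in A .
\]
The constant $C$ is absolute.
\end{theorem}

Where the zero set curves both ways, a nodal domain cannot be touched from the
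outside by a large ball. This will produce exceptional points. Turning points
into volume loses a factor exponential in the dimension, so we argue on random
sections of dimension about $\log d$.

Say that a symmetric matrix $M$ is \emph{$\delta$-split} on a subspace $V$ if
$V$ contains a two-dimensional subspace on which $e^TMe\ge\delta|e|^2$, and
another on which $e^TMe\le-\delta|e|^2$. The property persists when $V$ is
enlarged.

\begin{lemma}\label{l:split}
There are absolute constants $c_0>0$ and $k_0$ such that the following holds.
Let $M$ be a symmetric $d\times d$ matrix with $\tr M=0$, $|M|=1$ and
$\|M\|\le d^{-1/4}$. Let $k$ be even, $k_0\le k\le d^{1/4}$. With probability
at least $1-e^{-c_0k^2}$, $M$ is $d^{-1}$-split on a uniformly chosen
$k$-dimensional subspace.
\end{lemma}

\begin{proof}
Take the subspace to be the range of a $d\times k$ matrix $G$ with independent
standard normal entries, and put $W=G^TMG$. For a symmetric matrix $B$, the
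Hanson--Wright inequality and a $1/4$-net of $S^{k-1}$ give
\[
P\bigl(\|G^TBG-(\tr B)I\|>2t\bigr)\le
2\cdot9^k\exp\Bigl\{-c\min\Bigl(\frac{t^2}{|B|^2},\frac t{\|B\|}\Bigr)\Bigr\}.
\]
Apply this with $(B,t)=(I,d/2)$, $(M^2,1/4)$ and $(M,k)$. Since $\|M^2\|$ and
$|M^2|^2$ are at most $d^{-1/2}$, outside an event of probability $e^{-ck^2}$
we have
\begin{equation}\label{e:three}
\|G\|^2\le2d,\qquad G^TM^2G\succeq\tfrac12I,\qquad\|W\|\le2k .
\end{equation}

Split $G=(G_1,G_2)$ into two blocks of $k/2$ columns. Given $G_2$, the block
$G_1^TMG_2$ of $W$ has independent centered normal rows with covariance
$\Sigma=G_2^TM^2G_2$. So it equals $Z\Sigma^{1/2}$, with $Z$ a
$(k/2)\times(k/2)$ matrix of independent standard normals. On \eqref{e:three}
we have $\Sigma\succeq I/2$, and hence $\|W\|_1\ge\|Z\|_1/\sqrt2$. The median
of $\|Z\|_1\ge|Z|^2/\|Z\|$ is at least $ck^{3/2}$, and $\|\cdot\|_1$ is
$\sqrt k$-Lipschitz. By Gaussian concentration there is an absolute $c_1>0$
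such that
\[
\|W\|_1\ge4c_1k^{3/2}
\]
outside a further event of probability $e^{-ck^2}$. The Hanson--Wright
inequality for the block diagonal matrix with $k$ copies of $M$ gives
$|\tr W|\le2c_1k^{3/2}$, with an exceptional probability of the same form.

On the remaining event the positive eigenvalues of $W$ sum to
$(\|W\|_1+\tr W)/2\ge c_1k^{3/2}$. The largest is at most $2k$, so for
$k\ge k_0$ the second largest is at least $2$. For $b$ in the span of the two
corresponding eigenvectors, $(Gb)^TM(Gb)\ge2|b|^2\ge|Gb|^2/d$. The same
argument applies to $-M$.
\end{proof}

Call $y$ a \emph{$V$-saddle point} of the wave $g$ if $M_g(y)$ is
$(4d)^{-1}$-split on $V$, and $|\nabla g|$, $|\nabla^3g|$ are at most $50d$ on
$B(y,1)$.

\begin{lemma}\label{l:stable}
Suppose that $w\notin\cE(g)$ and that $M_g(w)$ is $(2d)^{-1}$-split on $V$.
Then every $y\in B(w,d^{-3})$ is a $V$-saddle point.
\end{lemma}

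\begin{proof}
By \eqref{e:typ}, $|\nabla^ng(w)|\le2^{n/2}d$ for all $n$. The Taylor series
of $g$ at $w$ therefore converges everywhere, and represents $g$ by
analyticity. It gives $|\nabla^ng(y')|\le2^{n/2}d\,e^{\sqrt2|y'-w|}$, which is
at most $50d$ for $n\le3$ and $|y'-w|\le2$. In particular,
$\|M_g(y)-M_g(w)\|\le50d^{-2}\le(4d)^{-1}$.
\end{proof}

For the rest of the section we fix three scales,
\[
\ell=d^2,\qquad\rho=d^3,\qquad L=d^5 .
\]

\begin{lemma}\label{l:slice}
Let $g$ and $\Omega$ be as in Theorem \ref{t:geom}, let $x\in\Omega$, and let
$\Pi=x+V$ for a subspace $V$. Suppose that all points of $\Pi\cap B(x,2L)$ are
$V$-saddle points. Then for every $p\in\Pi$ with $|p-x|\le L$, the set
$\Omega\cap\Pi\cap B(p,2\rho)$ contains a ball of $\Pi$ of radius $d^{-9}$.
\end{lemma}

\begin{proof}
We may assume that $g>0$ on $\Omega$. Since zero is a regular value, each
point of $\partial\Omega$ has a neighborhood in which $\{g>0\}$ coincides with
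$\Omega$.

We first show that $p$ is at distance less than $\rho$ from $\Omega\cap\Pi$.
Otherwise some point $p_0$ of the segment $[x,p]$ is at distance exactly
$\rho$ from $\Omega\cap\Pi$. Let $y$ be a nearest point to $p_0$ in the
closure of this set. Then $y\in\partial\Omega$ and $g(y)=0$. Near $y$ we have
$g\le0$ on $\Pi\cap B(p_0,\rho)$, and hence on its closure. As $y$ is a
$V$-saddle point and $\nabla^2g(y)=M_g(y)$, there is a unit vector $e\in V$,
orthogonal to $y-p_0$, with $\partial_e^2g(y)\ge(4d)^{-1}$. The function
\[
t\mapsto g\bigl(p_0+(y-p_0)\cos(t/\rho)+\rho e\sin(t/\rho)\bigr)
\]
has a local maximum at $t=0$. But its second derivative there is at least
$(4d)^{-1}-50d/\rho>0$, a contradiction.

Now take $p'\in\Omega\cap\Pi\cap B(p,\rho)$. If $\Pi\cap B(p',1)\subset\Omega$,
we are done. If not, there is $y\in\Pi\cap\partial\Omega$ with $|y-p'|<1$.
Choose a unit vector $e\in V$ with $\partial_e^2g(y)\ge(4d)^{-1}$, and choose
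its sign so that $\partial_eg(y)\ge0$. For $0<t\le d^{-3}$,
\[
g(y+te)\ge\frac{t^2}{8d}-9dt^3\ge\frac{t^2}{16d}\,.
\]
So these points lie in $\Omega$, and $g(y+d^{-3}e)\ge d^{-7}/16$. By the
gradient bound, $g$ is positive on $B(y+d^{-3}e,d^{-9})$. This ball is
therefore contained in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:geom}]
\emph{Step 1: choice of $A$.} Let $\lambda(D)$ be the bottom of the Dirichlet
spectrum of $-\Delta$ in an open set $D$. Then $\lambda(\Omega)=1$ and
$\lambda(B_\ell)=j^2/\ell^2\le d^{-2}$. A theorem of Lieb \cite{Li} states
that for nonempty open $D,D'$ and $\varepsilon>0$ there is $z$ with
$\lambda(D\cap(D'+z))<\lambda(D)+\lambda(D')+\varepsilon$. So some $z$
satisfies $\lambda(\Omega\cap B(z,\ell))\le1+2d^{-2}$, and the Faber--Krahn
inequality yields
\[
\vol(\Omega\cap B(z,\ell))\ge\omega_dj^d(1+2d^{-2})^{-d/2}\ge v .
\]
As $\Omega$ is bounded, the set of $z$ with
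$\vol(\Omega\cap B(z,\ell))\ge v$ is compact. Fix a point $z$ of this set
whose first coordinate $z_1$ is largest, and put $A=\Omega\cap B(z,\ell)$.

\emph{Step 2: many sections contain a point that is not a saddle.} Let $k$ be
the smallest even integer exceeding $(10/c_0)\log d$, and let $m=k+1$. Let $V$
be a uniformly chosen $m$-dimensional subspace. We claim that for each
$x\in A$,
\begin{equation}\label{e:half}
P\bigl((x+V)\cap B(x,2L)\text{ contains a point that is not a $V$-saddle point}
\bigr)\ge\tfrac12 .
\end{equation}
Consider
\[
\Omega'=\{y\in\Omega:\ y_1>z_1+\ell,\ L/2<|y-x|<2L\}.
\]
If $B(z',\ell)$ meets $\Omega'$, then $z'\in B(x,3L)$ and $z_1'>z_1$. The
second inequality implies $\vol(\Omega\cap B(z',\ell))<v$. Integrating over
$z'$, and using $v\le\omega_dd^d$, we get
\[
\vol(\Omega')\le\frac{v\vol(B_{3L})}{\vol(B_\ell)}\le\omega_d(3L/d)^d .
\]
In polar coordinates about $x$, with $\vol_m$ the $m$-dimensional volume,
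\begin{equation}\label{e:section}
E\vol_m\bigl(\Omega'\cap(x+V)\bigr)
=\int_{\Omega'}\frac{m\omega_m}{d\omega_d}|y-x|^{m-d}dy
\le\omega_mL^m(6/d)^d .
\end{equation}

Let $e_1$ be the first coordinate vector. With probability at least
$1-Cd^{-1/2}$, its projection on $V$ has length at least $1/d$. Suppose that
this happens and that the event in \eqref{e:half} fails. Let $e$ be the unit
vector in the direction of the projection, and apply Lemma \ref{l:slice} with
$p=x+Le$. Since $p_1\ge z_1-\ell+L/d>z_1+\ell+2\rho$, the ball provided by the
lemma lies in $\Omega'$. Thus
$\vol_m(\Omega'\cap(x+V))\ge\omega_md^{-9m}$. By \eqref{e:section} and
Markov's inequality, this has probability at most $d^{14m}(6/d)^d$, which
tends to zero. This proves \eqref{e:half}.

\emph{Step 3: counting.} Choose $x$ uniformly in $A$, independently of $V$.
Given both, choose $Y$ uniformly in $V\cap B_{3L}$, and let $w=x+Y$. Put
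\[
q=\tfrac14(3d^8)^{-m}.
\]
By \eqref{e:half}, with probability at least $\frac12(d^{-3}/3L)^m=2q$ the
point $w$ lies within $d^{-3}$ of a point that is not a $V$-saddle point. By
Lemma \ref{l:stable},
\begin{equation}\label{e:two}
P(w\in\cE(g))+
P\bigl(w\notin\cE(g),\ M_g(w)\text{ is not $(2d)^{-1}$-split on }V\bigr)\ge2q .
\end{equation}
By rotation invariance, given $(x,Y)$ the subspace $V$ is uniform among the
$m$-dimensional subspaces containing $Y$. It can therefore be realized as the
span of $Y$ and an independent uniform $k$-dimensional subspace of $\bbr^d$.
If $w\notin\cE(g)$, then $|M_g(w)|\ge1/2$ and Lemma \ref{l:split} applies to
$M_g(w)/|M_g(w)|$. So the second term in \eqref{e:two} is at most
$e^{-c_0k^2}$, and this is at most $q$ by the choice of $k$. Consequently
$P(w\in\cE(g))\ge q$.

Given $Y$, the point $w$ is uniform on $A+Y\subset B(z,4L)$. It follows that
\[
\vol(\cE(g)\cap B(z,4L))\ge q\vol(A)\ge qv .
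\]
Finally, $q\ge e^{-C\log^2d}$, and $B(z,4L)\subset B(x,5L)$ for every
$x\in A$.
\end{proof}

\section{The monochromatic wave}\label{s:mono}

We now compare the cost of an arbitrary bounded nodal domain with that of a
round one.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that, for all sufficiently large $d$,
the Nazarov--Sodin constant of the monochromatic wave satisfies
\eqref{e:main}. In particular,
\begin{equation}\label{e:twoterm}
\log\log\frac1{\nu_d}=d\log\frac e2+2^{1/3}|a_1|\,d^{1/3}+O(\log^2d).
\end{equation}
\end{theorem}

\begin{proof}
We begin with the upper bound on $\nu_d$. Let $S=5d^5$, and let
$t=ve^{-C\log^2d}$ be the volume in Theorem \ref{t:geom}. Note that $t\ge2$.
Each component of $\{X=0\}$ in $B_T$ is a closed hypersurface. It is the outer
boundary of a bounded nodal domain in $B_T$, and distinct components give
distinct, hence disjoint, domains. By Theorem \ref{t:geom},
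\[
v\,\mathcal N(T)\le\vol\bigl\{x\in B_T:\ \vol(\cE(X)\cap B(x,S))\ge t\bigr\}.
\]
Take expectations, and apply Theorem \ref{t:ld} with $u^2=t/(4SV_d)$. Since
$v\ge1$ and $v/V_d=1/(2\gamma_d)$,
\[
\nu_d\le P\bigl(\vol(\cE(X)\cap B_S)\ge t\bigr)
\le\exp\Bigl\{-\frac{e^{-C\log^2d}}{80\,d^5\gamma_d}\Bigr\}.
\]
After enlarging $C$, this is the first inequality in \eqref{e:main}.

For the lower bound on $\nu_d$, regard $R$ as a function of $r=|x|$. Then
\[
R(r)=\Gamma(d/2)(2/r)^{d/2-1}J_{d/2-1}(r),\qquad R''+\frac{d-1}rR'+R=0 .
\]
Since $\gamma_d=2^d\Gamma(d/2+1)^2/j^d$, \eqref{e:bessel} gives $R'(j)<0$ and
\[
R'(j)^2=\gamma_d\,(j/d)^2J_{d/2-1}'(j)^2\ge c\,d^{-4/3}\gamma_d .
\]
The function $y(s)=R(j+s)/R'(j)$ satisfies $y(0)=0$, $y'(0)=1$ and
$|y''|\le3|y'|+|y|$ for $s\ge0$. Hence $1/2\le y'\le3/2$ on $[0,1/10]$. With
$r_0=j+1/10\le d$ we conclude that
\begin{equation}\label{e:barrier}
R(r_0)<0,\qquad R(r_0)^2\ge c\,d^{-4/3}\gamma_d .
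\end{equation}

Write $X=X(0)R+Y$. The field $Y$ is independent of $X(0)$ and vanishes at the
origin. Moreover,
\[
E(Y(x)-Y(x'))^2\le E(X(x)-X(x'))^2\le|x-x'|^2/d .
\]
By the Sudakov--Fernique inequality, $E\sup_{B_{r_0}}Y\le r_0\le d$. So
$\sup_{B_{r_0}}Y<2d$ with probability at least $1/2$. If in addition
$X(0)>2d/|R(r_0)|$, then $X$ is positive at the origin and negative on
$\partial B_{r_0}$, so $B_{r_0}$ contains a component of the zero set. Placing
such balls in disjoint cubes, we obtain
\[
\nu_d\ge\tfrac12(2r_0)^{-d}\exp\{-4d^2/R(r_0)^2\}.
\]
Together with \eqref{e:barrier}, this proves the second inequality in
\eqref{e:main}.

Finally, Stirling's formula and \eqref{e:bessel} show that
\[
\log\frac1{\gamma_d}=d\log\frac j2-2\log\Gamma\Bigl(\frac d2+1\Bigr)
=d\log\frac e2+2^{1/3}|a_1|d^{1/3}+O(\log d),
\]
which gives \eqref{e:twoterm}.
\end{proof}

\begin{remark}\rm
The shift used in the lower bound is a multiple of $R$. By the mean value
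property of waves, it is also a multiple of the potential of the uniform
measure on $\partial B_{r_0}$, whose energy is $D(r_0)=R(r_0)^2$. It thus has
the form of the most likely shape found in \cite{AS}, and the theorem can be
read as
\[
\log(1/\nu_d)=e^{O(\log^2d)}/D(r_0).
\]
We have not determined the remaining factor. The loss $e^{C\log^2d}$ comes
from the volume ratios on the random sections.
\end{remark}

\section{Other isotropic fields}\label{s:other}

When $|\xi|$ is not constant, the Faber--Krahn inequality no longer forbids
very small components. These turn out to give the correct rate. The upper
bounds below follow the critical point count of \cite{GW16a,GW17}, and the
point is that they are attained. Constants may now depend on the parameter $a$
of the band.

\begin{theorem}\label{t:other}
As $d\to\infty$,
\begin{align*}
\log\nu_d&=-\frac{\log3}4\,d^2+o(d^2)&&\text{for the Bargmann--Fock field,}\\
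\log\nu_d&=-\frac14\,d^2\log d+O(d^2)&&\text{for each band-limited field.}
\end{align*}
\end{theorem}

Let $A_{n,\tau}$ be the centered Gaussian symmetric $n\times n$ matrix with
\begin{equation}\label{e:A}
\Var\langle B,A_{n,\tau}\rangle=2|B|^2-2(1-\tau)(\tr B)^2/n
\end{equation}
for symmetric $B$. For $\tau=1$ this is the Gaussian orthogonal ensemble. Let
$p(n,\tau)$ be the probability that $A_{n,\tau}$ is positive definite. For the
field $X$ put
\[
\kappa=\frac{E|\xi|^2}d,\qquad s^2=\frac{E|\xi|^4}{d(d+2)},\qquad
\tau=\frac{\Var|\xi|^2}{2ds^2},\qquad\tau'=\frac{1+(d-1)\tau}d\,.
\]
For the Bargmann--Fock field all four numbers equal $1$. For a band-limited
field $E|\xi|^2$ and $E|\xi|^4$ tend to $1$ and $\Var|\xi|^2\sim4/d^2$, so all
four lie between $c/d$ and $C/d$.

The identity $E(\xi^TB\xi)^2=s^2(2|B|^2+(\tr B)^2)$ shows that
\[
\nabla^2X(0)=H-\kappa X(0)I,
\]
where $X(0)$, $\nabla X(0)$ and $H$ are independent, and $H$ has the law of
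$sA_{d,\tau}$. By \eqref{e:A}, the matrix $H'$ obtained by deleting the first
row and column of $H$ has the law of $sA_{d-1,\tau'}$.

\begin{lemma}\label{l:goe}
We have $\log p(n,1)=-\frac14n^2\log3+o(n^2)$. Uniformly in
$c/n\le\theta\le C/n$, we have $\log p(n,\theta)=-\frac14n^2\log n+O(n^2)$.
\end{lemma}

\begin{proof}
The first statement is known. The constant was computed in \cite{DM}; for the
rigorous asymptotics see \cite{BG97,BG13}.

For the second, write $A=A_{n,\theta}=A^\circ+\zeta I$ with $A^\circ$
traceless. Then $A^\circ$ is an isotropic Gaussian vector with variance $2$
per coordinate, and $\zeta$ is an independent normal variable with variance
$2\theta/n$. The density of $A$ with respect to $dA=\prod_{i\le i'}dA_{ii'}$
is at most
\[
e^{Cn^2}e^{-(\tr A)^2/(4n\theta)}\le e^{C'n^2}e^{-n\tr A}.
\]
The Wishart integral is
\[
\int_{A\succ0}e^{-n\tr A}dA=n^{-n(n+1)/2}\pi^{n(n-1)/4}
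\prod_{i=1}^n\Gamma\Bigl(\frac{i+1}2\Bigr)=e^{-\frac14n^2\log n+O(n^2)},
\]
which gives the upper bound.

Conversely, $A$ is positive definite if $\zeta\ge1$ and $\|A^\circ\|<1$. The
first event has probability at least $e^{-Cn^2}$. For the second, recall that
$P(\|A^\circ\|<C\sqrt n)\ge1/2$. Contracting a set in $\bbr^N$ by a factor
$b<1$ multiplies its centered Gaussian measure by at least $b^N$. Hence
$P(\|A^\circ\|<1)\ge\frac12(C\sqrt n)^{-n(n+1)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:other}]
By Lemma \ref{l:goe} it suffices to show that
\begin{equation}\label{e:sandwich}
e^{-Cd\log d}\,p(d,\tau)^{d/(d-1)}\le\nu_d\le
e^{Cd\log d}\,p(d-1,\tau')^{(d-1)/d}.
\end{equation}

Each compact component of the zero set has a point at which $x_1$ is maximal.
At this point $F=(X,\partial_2X,\ldots,\partial_dX)$ vanishes, and the Hessian
of $X$ in the variables $x_2,\ldots,x_d$ is semidefinite. Almost surely all
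zeros of $F$ are nondegenerate, so this Hessian is in fact definite. The
Kac--Rice formula \cite[Chapter 6]{AW} gives
\[
\nu_d\le(2\pi)^{-d/2}\kappa^{-(d-1)/2}\,E|\partial_1X(0)|\;
E\bigl[\,|\det H'|\,;\ H'\text{ is definite}\bigr].
\]
We have $|\det H'|\le|H'|^{d-1}$, and the $L^{d^2}$ norm of $|H'|$ is at most
$d^C$. H\"older's inequality with exponent $d$ now yields the upper bound in
\eqref{e:sandwich}.

For the lower bound let $\delta=sd^{-2}$ and $\varepsilon=\delta d^{-3}$.
Consider the event
\begin{equation}\label{e:oval}
0<X(0)\le\frac{\delta\varepsilon^2}8,\qquad
|\nabla X(0)|\le\frac{\delta\varepsilon}8,\qquad H\preceq-\delta I .
\end{equation}
The three conditions are independent. The first two together have probability
at least $e^{-Cd\log d}$. The shift $d^{-2}I$ has Cameron--Martin norm
$d^{-2}\sqrt{d/2\tau}\le1$ for $A_{d,\tau}$. So the Cameron--Martin formula
and H\"older's inequality give
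\[
p(d,\tau)\le e^{(d-1)/2}P(H\preceq-\delta I)^{(d-1)/d}.
\]
Thus \eqref{e:oval} has probability at least
$e^{-Cd\log d}p(d,\tau)^{d/(d-1)}$. By Lemma \ref{l:goe} this is at least
$e^{-Cd^2\log d}$.

Next consider the Gaussian process $\partial_e^3X(x)$, indexed by
$(x,e)\in B_1\times S^{d-1}$. Its variance is at most $Cd^3$, and it is
$Cd^2$-Lipschitz in $L^2$, because $E|\xi|^{2n}\le Cd^n$ for $n\le4$. By the
Sudakov--Fernique inequality its expected supremum is at most $Cd^{5/2}$. By
Gaussian concentration its supremum exceeds $d^3$ with probability at most
$e^{-cd^3}$. Removing this event from \eqref{e:oval} loses at most half of the
probability.

On what remains, $\nabla^2X(0)\preceq-\delta I$, and Taylor's formula gives,
for $|x|=\varepsilon$,
\[
X(x)\le\delta\varepsilon^2\Bigl(\frac18+\frac18-\frac12+\frac16\Bigr)<0<X(0).
\]
Hence $B_\varepsilon$ contains a component of the zero set. Placing such balls
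in disjoint unit cubes proves the lower bound in \eqref{e:sandwich}.
\end{proof}

\end{document}
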